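\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Comments}{Comments}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sto}{\mathrm{Sto}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\git}{/\!\!/}
\newcommand{\zd}{z\tfrac{d}{dz}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
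\DeclareMathOperator{\slope}{slope}

\title[Moduli spaces for all parameters]{Moduli spaces for ${\rm P}_5$ and for irregular connections on curves, for all parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider stable parabolic connections of any rank on any curve. The formal type may be ramified, and the exponents may be resonant or reducible. We show that the Riemann--Hilbert morphism identifies their moduli space, over every admissible deformation, with a fixed smooth monodromy space. The latter is a crepant resolution of the components of the wild character variety that it meets, and these components are normal. The geometric Painlev\'e property follows for all exponents. For ${\rm P}_5$ this removes every restriction from a theorem of van der Put and Top.
\end{abstract}

\maketitle

\section{Introduction and summary}

The Riemann--Hilbert morphism sends a linear differential equation to its monodromy and Stokes matrices. When it trivializes a family of moduli spaces of connections, the isomonodromy equations have the Painlev\'e property. Van der Put and Top \cite{PT} carry out this programme for the fifth Painlev\'e equation ${\rm P}_5$. Their main result \cite[Theorem~6.1]{PT} is an analytic isomorphism
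\[
\cM(\theta_0,\theta_1,\theta_\infty)\longrightarrow \cR^{\rm geom}(\theta_0,\theta_1,\theta_\infty)\times\C
\]
between a space of rank two connections and a monodromy space times a line. It assumes a condition ``restr'', which excludes infinitely many planes of parameters. For certain further parameters, called exceptional, part of the reducible locus is deleted from both sides.

In this paper both restrictions are removed. So is the restriction to ${\rm P}_5$: the curve, the rank and the singularities are arbitrary.

\subsection{Description of $\cM$ and $\cR^\beta(a)$}

The data are a curve $C$ of genus $g$, a non-empty finite set $D\subset C$, a rank $n$, a formal type $\Theta$, exponents $\lambda=(\lambda_j)_{j\in J}$ and generic parabolic weights $\alpha$; see Section~\ref{sec:S}. The only condition on $\lambda$ is the Fuchs relation. The triple $(C,D,\Theta)$ may vary in an admissible family over a smooth connected variety $B$, with universal covering $\widetilde B$. Put
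\[
a_j=e^{-2\pi i\lambda_j},\qquad \beta_j=\alpha_j-\operatorname{Re}\lambda_j .
\]
Let $\cR(a)$ be the wild character variety, i.e., the affine quotient of the monodromy data whose formal monodromies have eigenvalues $a$. Let $\cR^\beta(a)$ be the space of $\beta$-stable monodromy data with flags invariant under the formal monodromies. Both are taken at a base point of $B$.

\begin{Theorem}\label{main}
For all such data the following holds.
\begin{enumerate}
\item The stable parabolic connections have a fine moduli space $\cM$. It is a separated algebraic space, smooth and of finite type over $B$.
\item The extended Riemann--Hilbert morphism
\[
\RH^+\colon\ \cM\times_B\widetilde B\longrightarrow \cR^\beta(a)\times\widetilde B
\]
is an analytic isomorphism.
\item The image $\cR^\circ(a)$ of $\cR^\beta(a)\to\cR(a)$ is open and closed, and does not depend on the weights. It is normal, and $\cR^\beta(a)\to\cR^\circ(a)$ is a projective crepant resolution.
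\item Suppose that $\cM\neq\varnothing$, and that at some point of $D$ all non-zero differences of generalized eigenvalues have slope $\geq1$. Then $\cR^\circ(a)=\cR(a)$.
\end{enumerate}
\end{Theorem}

\begin{Comments}\quad
\begin{enumerate}
\item The slope condition in (4) holds at every unramified point, and in particular at every regular singular point.
\item For ${\rm P}_5$ the result reads: \emph{for every $(\theta_0,\theta_1,\theta_\infty)\in\C^3$, the space of connections of \cite{PT}, with nothing deleted, is analytically isomorphic to the product of $\C$ and the minimal resolution of the cubic monodromy surface} (Corollary~\ref{cor:P5}). Two things make this possible. The stability condition on the monodromy side is allowed to depend on the exponents. Further, split modules are kept, since they can be stable as parabolic modules.
\item We do not know whether the slope condition in (4) can be dropped. We do not prove that $\cM$ is quasi-projective, and we do not discuss symplectic forms.
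\end{enumerate}
\end{Comments}

Section~\ref{sec:S} defines the objects and translates parabolic structures into flags. The monodromy space is built in Section~\ref{sec:R}. Parts (3) and (4) are proved in Section~\ref{sec:res}, by letting $a$ vary. Section~\ref{sec:fam} treats families of connections, and Section~\ref{sec:M} proves (1) and (2). Section~\ref{sec:P5} returns to ${\rm P}_5$ and to the Lax pairs of Noumi--Yamada.

\subsection*{Comparison with work of Inaba, Saito and others}

For regular singularities, Inaba--Iwasaki--Saito \cite{IIS} and Inaba \cite{In1} show that the Riemann--Hilbert morphism is a proper bimeromorphic map onto the character variety, outside a few small cases. Yamakawa \cite{Ya} identifies its source with a moduli space of filtered local systems. The rule $\beta=\alpha-\operatorname{Re}\lambda$ goes back to Simpson \cite{Sim}; see also \cite{Bo2}.

For irregular singularities the closest result is that of Inaba--Saito \cite{IS}, which follows Boalch \cite{Bo1}. They obtain an analytic isomorphism and the geometric Painlev\'e property for unramified types of generic form, with non-resonant and irreducible exponents. Moduli spaces for generic ramified types are constructed in \cite{In2,IK}, and their isomonodromic deformation in \cite{In3}. The recent treatment of ${\rm P}_5$ in \cite{Mor} states the isomorphism for generic parameters.

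Several ingredients below are known. The correspondence between single modules and Stokes data is classical, and Mochizuki \cite[Chapter~4]{Mo} extends it to lattices and integrable families. The varieties of Stokes data, their smoothness and their transport over $B$ are due to Boalch \cite{Bo3} and Boalch--Yamakawa \cite{BY}. Huang--Sun \cite{HS} construct moduli spaces of filtered Stokes local systems by the method of King \cite{Ki}. The trace argument in Section~\ref{sec:M} follows \cite{In1,IS}.

As far as we know, parts (2) and (3) are new for irregular connections with resonant or reducible exponents and for general ramified types, apart from individual Painlev\'e equations.

\section{The set $\mathbf S(\Theta,\lambda,\alpha)$ of differential modules}\label{sec:S}

Let $C$ be a smooth connected projective curve over $\C$. At $x\in D$ choose a local coordinate $z$. Put $w=z^{1/N}$ for a fixed $N\geq 1$, and $\sigma(w)=e^{2\pi i/N}w$.

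\emph{The formal type.} For each $x$ we are given a finite $\sigma$-stable set $\Theta_x\subset w^{-1}\C[w^{-1}]$ of \emph{generalized eigenvalues} $q$. They have multiplicities $n_q\geq1$, constant on orbits and with sum $n$. The \emph{slope} of $q$ is its degree in $z^{-1}$, and $\slope(0)=0$. For an orbit $I$, let $r_I$ be its size and $n_I$ its multiplicity. Choose $q_I\in I$ and put $w_I=w^{N/r_I}$. The point $x$ is \emph{unramified} if all $r_I=1$.

Let $M$ be a differential module of dimension $n$ over $\C(C)$, with no singularities outside $D$. Write $\delta=\nabla_{zd/dz}$. We say that $M$ has \emph{type $\Theta$} if at every $x\in D$
\[
\C(\!(z)\!)\otimes M=\bigoplus_I M_I ,
\]
where $M_I$ has dimension $n_I$ over $\C(\!(w_I)\!)$ and $\delta_I:=r_I(\delta-q_I)$ is a regular singular operator on $M_I$ for the derivation $w_I\,d/dw_I$. By the formal classification \cite[Chapter~3]{PSi}, every module has a type, and morphisms and submodules respect this decomposition.

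\emph{The exponents.} Let $J$ be the set of triples $j=(x,I,k)$ with $1\leq k\leq n_I$, and put $r_j=r_I$. The triples with given $(x,I)$ form a \emph{block}. Inside a block we use $k$ as index. The exponents $\lambda\in\C^J$ must satisfy the Fuchs relation $\sum_j(\lambda_j+\frac{r_j-1}2)\in\Z$.

\emph{The parabolic structure.} This is, for each block, a chain of $\delta_I$-invariant $\C[\![w_I]\!]$-lattices
\[
\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_{n_I}=w_I\Lambda_0
\]
in $M_I$, such that $\Lambda_{k-1}/\Lambda_k$ is a line on which $\delta_I$ acts by $\lambda_k$. We extend the notation to $k\in\Z$ by $\Lambda_{k+n_I}=w_I\Lambda_k$ and $\lambda_{k+n_I}=\lambda_k+1$. A morphism of parabolic modules must map each $\Lambda_k$ into the corresponding lattice. The lattices $\bigoplus_I\Lambda_0$ define a vector bundle $E$ on $C$ with generic fibre $M$.

For a submodule $F\subset M$, let $J(F)$ be the set of $j=(x,I,k)$ with $\Lambda_{k-1}\cap F_I\neq\Lambda_k\cap F_I$. The residue theorem gives
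\begin{equation}\label{fuchs}
\deg(E\cap F)=-\sum_{j\in J(F)}\Big(\lambda_j+\frac{r_j-1}{2}\Big).
\end{equation}
Indeed, the index $j$ contributes the eigenvalues $(\lambda_j+m)/r_j$, $0\leq m<r_j$, to the residue of $\delta-q_I$, and the trace of $q_I$ has no constant term.

\emph{Stability.} The weights are real numbers with $\alpha_1<\dots<\alpha_{n_I}<\alpha_1+1$ in each block. The parabolic degree of $F$ is $\deg(E\cap F)+\sum_{j\in J(F)}(\alpha_j+\frac{r_j-1}2)$. By \eqref{fuchs} it equals $\sum_{j\in J(F)}\beta_j$. Further, $\sum_{j\in J(F)}r_j=|D|\dim F$. For $\varnothing\neq J'\subset J$ put
\[
\bar\beta(J')=\sum_{j\in J'}\beta_j\Big/\sum_{j\in J'}r_j .
\]
We call $M$ \emph{stable} if $\bar\beta(J(F))<\bar\beta(J)$ for all submodules $F\neq0,M$. Let $\mathbf S(\Theta,\lambda,\alpha)$ be the set of isomorphism classes of stable parabolic modules.

The weights are \emph{generic} if $\bar\beta(J')\neq\bar\beta(J)$ for all $\varnothing\neq J'\subsetneq J$. For any given $\lambda$, this excludes finitely many hyperplanes of weights. A small change of generic weights does not affect stability. \emph{So we assume from now on that the $\beta_j$ are rational and distinct.}

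Let $V_I$ be the solution space of $(M_I,\delta_I)$ and $h_I$ its monodromy. We label the graded lines of a complete flag in $V_I$ by the indices of the block, in order of decreasing $\beta_j$, starting with the smallest subspace.

\begin{Lemma}\label{lem:flag}
The parabolic structures on $M$ correspond bijectively to the systems of complete $h_I$-invariant flags in the $V_I$ such that $h_I$ acts by $a_j$ on the line labelled $j$. A morphism respects the parabolic structures if and only if it respects the flags. The set $J(F)$ consists of the labels at which the flags induced on the solution spaces of the $F_I$ jump.
\end{Lemma}

\begin{proof}
For $c\in\C$ let $M_I^c$ be the generalized eigenspace of $\delta_I$ for $c$. Then $w_IM_I^c=M_I^{c+1}$, and $M_I=\bigoplus_{0\leq\operatorname{Re}c<1}\C(\!(w_I)\!)\otimes M_I^c$. Put $\Lambda=\bigoplus_{0\leq\operatorname{Re}c<1}\C[\![w_I]\!]\otimes M_I^c$. Any invariant lattice lies between $w_I^m\Lambda$ and $w_I^{-m}\Lambda$ for some $m$, and the quotient of these two lattices is a finite direct sum of spaces $M_I^c$. So an invariant lattice is the completed sum of its intersections with the $M_I^c$.

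A periodic chain $(\Lambda_k)$ is therefore the same as a system of invariant filtrations $k\mapsto\Lambda_k\cap M_I^c$, for $0\leq \operatorname{Re}c<1$. It has exponents $\lambda$ precisely when each filtration drops by one at the $k\in\Z$ with $\lambda_k=c$, and nowhere else. Write such a $k$ as $k_0+mn_I$ with $1\leq k_0\leq n_I$. Then $m=c-\lambda_{k_0}$. The $k$ are ordered like the numbers $\alpha_{k_0}+m=\beta_{k_0}+\operatorname{Re}c$. So smaller subspaces carry larger $\beta$.

The space $M_I^c$ is identified with the generalized eigenspace of $h_I$ for $e^{-2\pi ic}$, on which $h_I=\exp(-2\pi i\delta_I)$. There $h_I$ and $\delta_I$ have the same invariant subspaces. Finally, an invariant flag with a prescribed sequence of eigenvalues is the same as an invariant flag in each generalized eigenspace. All these steps commute with morphisms and with intersection by $F_I$.
\end{proof}

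\section{Definition of the monodromy space $\cR^\beta$}\label{sec:R}

\emph{The analytic data.} At $x\in D$ put $V=V_x=\bigoplus_qV_q$, where $V_q=V_I=\C^{n_I}$ for $q\in I$. Put $\varphi_q=-\int q\,dz/z$. A direction $d\in\mathbb R$ is \emph{singular} for a pair $q\neq q'$ if the leading term of $\varphi_q-\varphi_{q'}$ is real and negative for $\arg z=d$. Let
\[
\Sto_d=1+\bigoplus\Hom(V_{q'},V_q),
\]
with the sum over the pairs for which $d$ is singular. We may assume that $0$ is not singular. Let $d_1<\dots<d_m$ be the singular directions in $(0,2\pi)$.

For $h=(h_I)\in H_x:=\prod_I\GL(V_I)$, the formal monodromy $\gamma(h)$ maps each $V_q$ to $V_{\sigma q}$. It does so by $h_I$ if $\sigma q=q_I$, and by the identity otherwise. Consider tuples of matrices $A_i,A_i'\in\GL_n$ ($1\leq i\leq g$), links $T_x\colon\C^n\xrightarrow{\sim}V_x$, elements $h_x\in H_x$ and Stokes matrices $S_{x,d}\in\Sto_d$. Let $X$ be the affine scheme of the tuples with
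\begin{equation}\label{rel}
\mu:=\prod_{i=1}^g[A_i,A_i']\ \prod_{x\in D}T_x^{-1}\,\gamma(h_x)\,S_{x,d_m}\cdots S_{x,d_1}\,T_x=1,
\end{equation}
modulo the free action of $\GL_n$. Equivalently, one link is fixed. The group $H=\prod_xH_x$ acts on $X$, and the scalars act trivially.

We call the points of $X$ \emph{representations}. A morphism of representations is a system of linear maps on $\C^n$ and on the $V_I$ that commutes with all the matrices. Subrepresentations are defined accordingly. We use the following classical theorem; see \cite[Theorem~9.11]{PSi} for the local statement and \cite[Theorem~1.7]{PS}, \cite{Bo4} for the global one.

\smallskip
\emph{Taking analytic data is an equivalence from the modules of type $\Theta$ to the representations. It matches submodules with subrepresentations, and $h_I$ is the monodromy of $(M_I,\delta_I)$.}
\smallskip

\emph{The parameter space.} Taking determinants in \eqref{rel} shows that the eigenvalues of the $h_I$ give a point of $\cP/W$, where
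\[
\cP=\Big\{a\in(\C^*)^J:\ \prod_j(-1)^{r_j-1}a_j=1\Big\}
\]
and $W$ is the product of the symmetric groups of the blocks. Both $\cP$ and $\cP/W$ are smooth and irreducible. \emph{In this section and the next, $\beta$ is fixed and $a$ varies in $\cP$.} Put
\[
\cR=(X\git H)\times_{\cP/W}\cP .
\]
Its scheme-theoretic fibre over $a$ is the wild character variety $\cR(a)$.

Let $Z$ be the scheme of representations with a complete $h_I$-invariant flag in every $V_I$, labelled as in Section~\ref{sec:S}. The eigenvalues on the graded lines define $Z\to\cP$. A subrepresentation $\rho'$ has a set $J(\rho')$ of labels at which its induced flags jump. Let $Z^s$ be the set of points with $\bar\beta(J(\rho'))<\bar\beta(J)$ for all proper non-zero $\rho'$. By Lemma~\ref{lem:flag},
\begin{equation}\label{bij}
\mathbf S(\Theta,\lambda,\alpha)=\{H\text{-orbits in the fibre of }Z^s\text{ over }a\}.
\end{equation}

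\emph{Half periods.} The following device is taken from \cite{Bo3}. Let $k>0$ be the largest slope of a difference $q-q'$ at $x$. Let $L\subset\GL(V)$ be the block diagonal group for the equivalence relation $\slope(q-q')<k$. Then $\Sto_d=(\Sto_d\cap L)\ltimes U_d$, where $U_d=1+\fu_d$ collects the pairs of slope $k$. Each $\fu_d$ is a sum of blocks for $L$, so $L$ normalizes it.

Let $\tau$ be a non-singular direction. A pair with $\varphi_q-\varphi_{q'}=cz^{-k}+\cdots$, $c\neq0$, has one singular direction in $(\tau,\tau+\pi/k)$ if $\operatorname{Im}(ce^{-ik\tau})<0$, and none otherwise. Hence
\begin{equation}\label{half}
\fu_+=\bigoplus_{\tau<d<\tau+\pi/k}\fu_d,\qquad \fu_-=\bigoplus_{\tau-\pi/k<d<\tau}\fu_d
\end{equation}
are the nilradicals of opposite parabolic groups $LU_\pm$. Filter $\fu_\pm$ by the distance of a block from the diagonal. This filtration shows that the product of the $U_d$ over either interval, in any order, is isomorphic to $U_\pm$ as a variety.

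\begin{Lemma}\label{lem:Y}
Let $S_d\in\Sto_d$ be given for all singular $d\in\mathbb R$. Let $Y_\tau\in\End V$ be locally constant on the non-singular directions, with $Y_{d+}=S_dY_{d-}S_d^{-1}$. Suppose that each $Y_{d-}$ is orthogonal to $\Lie\Sto_d$ for the trace form. Then $Y_\tau$ lies in $\bigoplus_q\End V_q$ and does not depend on $\tau$.
\end{Lemma}

\begin{proof}
For $\tau<d<\tau+\pi/k$ we have $S_d\in LU_+$. So $Y_\tau$ is orthogonal to $p_d\fu_dp_d^{-1}$ for some $p_d\in LU_+$. These spaces span $\fu_+$, because $L$ normalizes $\fu_d$ and $U_+$ acts trivially on the graded pieces of the filtration. In the same way $Y_\tau$ is orthogonal to $\fu_-$. Hence $Y_\tau\in\Lie L$ for all $\tau$.

The relation $S_dY_{d-}=Y_{d+}S_d$ now also holds for the component of $S_d$ in $L$. Induction on the number of eigenvalues, applied to each block of $L$, gives $Y_\tau\in\bigoplus\End V_q$. The diagonal part of the same relation then gives $Y_{d-}=Y_{d+}$.
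\end{proof}

\begin{Proposition}\label{prop:R}\quad
\begin{enumerate}
\item The set $Z^s$ is open, and $H/\C^*$ acts freely on it. There is a geometric quotient $\cR^\beta=Z^s/H$, and the natural map $\pi\colon\cR^\beta\to\cR$ is projective.
\item A non-zero flag-preserving morphism between points of $Z^s$ is an isomorphism. The flag-preserving endomorphisms of such a point are scalars.
\item The scheme $X$ is smooth. The map $\cR^\beta\to\cP$ is smooth, of pure relative dimension
\[
e=(2g-2+|D|)\,n^2+\sum_x\sum_{q,q'\in\Theta_x}n_qn_{q'}\slope(q-q')-|J|+2 .
\]
\item The canonical bundle of $\cR^\beta$ is trivial.
\end{enumerate}
\end{Proposition}

The fibre of $\cR^\beta$ over $a$ is the space $\cR^\beta(a)$ of the introduction.

\begin{proof}
(1) Subtract a multiple of $(r_j)$ from $\beta$ and rescale, so that $\beta\in\Z^J$ and $\sum\beta_j=0$. Let $\mathrm{gr}_j$ be the tautological graded line bundles on $Z$. Then $\bigotimes\mathrm{gr}_j^{-\beta_j}$ is ample relative to $X$ and is linearized for $H/\C^*$.

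A one-parameter subgroup of $H$ has a limit at $\rho\in X$ if and only if its descending weight filtration consists of subrepresentations $\rho^m$. Its Mumford weight is then $-\sum_m\sum_{j\in J(\rho^m)}\beta_j$. Every subrepresentation occurs in a two-step filtration of this kind. We apply the Hilbert--Mumford criterion for schemes projective over an affine scheme \cite{GHH}. As $\beta$ is generic, $Z^s$ is both the stable and the semistable locus. So the geometric quotient exists, and it is projective over $\cR$.

The stabilizer of a stable point is finite modulo $\C^*$. It is also the unit group of the algebra of flag-preserving endomorphisms. So this algebra is $\C$ and the action is free.

(2) The second statement was just proved. Suppose that a non-zero morphism has kernel $\rho'\neq0$ and image $\rho''$. Stability gives $\bar\beta(J\setminus J(\rho'))>\bar\beta(J)>\bar\beta(J(\rho''))$. But the isomorphism $\rho/\rho'\to\rho''$ respects the filtrations by $\beta$, so $\bar\beta(J\setminus J(\rho'))\leq\bar\beta(J(\rho''))$. Hence the morphism is bijective, and it maps each complete flag onto the corresponding flag.

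(3) At a solution of \eqref{rel}, let $Y\in\End\C^n$ be orthogonal to all variations of $\mu$ that come from the $A_i,A'_i,T_x,S_{x,d}$. We treat the factors of $\mu$ from left to right. Varying $A_i,A_i'$ shows that $Y$ commutes with both. Varying $T_x$ shows that $Y_0=T_xYT_x^{-1}$ commutes with $\gamma S_{d_m}\cdots S_{d_1}$, where $\gamma=\gamma(h_x)$.

Put $S_{d+2\pi}=\gamma^{-1}S_d\gamma$, and define $Y_\tau$ from $Y_0$ by the rule of Lemma~\ref{lem:Y}. Then $Y_{\tau+2\pi}=\gamma^{-1}Y_\tau\gamma$. Varying the $S_d$ gives the hypothesis of that lemma. So $Y_0$ is block diagonal and commutes with the $S_d$ and with $\gamma$. In other words, $Y$ is an endomorphism of the representation, with components $Y_I\in\End V_I$.

If $Y$ is also orthogonal to all variations of the $h_I$, then $Y=0$. So $\mu$ is a submersion and $X$ is smooth.

Now let $\widehat Z$ be the smooth variety of all tuples with invariant flags, without the relation \eqref{rel}. It is smooth over $(\C^*)^J$. With $a$ and the flag fixed, $h_I$ can still be multiplied by the unipotent radical of the stabilizer of the flag. Orthogonality to these variations means that $Y_I$ preserves the flag. At a stable point, $Y$ is then a scalar by (2). So $\mu$ maps the fibre of $\widehat Z$ over $a\in\cP$ submersively to $\mathrm{SL}_n$ at stable points. Hence $Z^s\to\cP$ is smooth. The same holds for $\cR^\beta\to\cP$, because $Z^s\to\cR^\beta$ is a principal bundle by Luna's slice theorem.

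Let $m(I,I')$ be the number of triples $(d,q,q')\in(0,2\pi)\times I\times I'$ with $d$ singular for $(q,q')$. Counting over $N$ turns gives $m(I,I')=\sum_{q\in I,\,q'\in I'}\slope(q-q')$. This determines $\dim\widehat Z$, and the formula for $e$ follows.

(4) We construct a volume form on $\widehat Z$ invariant under $\GL_n\times H$. Take Haar forms on the $A_i,A'_i,T_x$. The pairs ($h_I$, flag) form the variety $\GL(V_I)\times^{\mathrm B}\mathrm B$, with $\mathrm B$ a Borel group acting on itself by conjugation. It has an invariant volume form, since the determinants of $\mathrm B$ on $\Lie\mathrm B$ and on $\End V_I/\Lie\mathrm B$ cancel. The group $H_x$ acts linearly on $\prod_d\Sto_d$, with determinant $1$ because $m(I,I')=m(I',I)$.

At stable points $\mu\colon\widehat Z\to\GL_n$ is an equivariant submersion. So the stable part of $\mu^{-1}(1)$ has an invariant volume form. This form descends to the quotient by the free action of the reductive group $(\GL_n\times H)/\C^*$.
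\end{proof}

\begin{Proposition}\label{prop:irr}
Suppose that at some $x\in D$ one has $\slope(q-q')\geq1$ for all $q\neq q'$. Then $X$ is irreducible or empty.
\end{Proposition}

\begin{proof}
Call a morphism \emph{good} if it is smooth and its fibres are irreducible or empty. The inverse image of an irreducible variety under a good map is irreducible or empty. So good maps are stable under composition and base change.

Put $L_0=\prod_q\GL(V_q)$ and $\gamma_0=\gamma(1)$. Let the formal monodromy at $x$ range over all of $\gamma_0L_0$. This multiplies $X$ by a product of general linear groups, so it does not affect the claim. Let $k_1<\dots<k_s$ be the slopes of the non-zero differences. Let $L_i$ be the block diagonal group for the relation $\slope(q-q')\leq k_i$. We show by induction that the product map
\[
\nu_i\colon\ \gamma_0L_0\times\prod_d(\Sto_d\cap L_i)\longrightarrow\gamma_0L_i
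\]
is good. The map $\nu_0$ is the identity.

Write $\Sto_d\cap L_i=(\Sto_d\cap L_{i-1})\ltimes U_d$, and move all factors from $L_{i-1}$ to the left. After this change of coordinates, $\nu_i$ is $\nu_{i-1}\times\mathrm{id}$ followed by the product map $\gamma_0L_{i-1}\times\prod_dU_d\to\gamma_0L_i$. Since $k_i\geq1$, the interval $(0,2\pi)$ contains two half periods. By \eqref{half}, applied in each block of $L_i$, the last map has the form $(l,u_+,u_-,u')\mapsto lu_+u_-u'$. Here $u'$ runs through an affine space $U'$ of remaining factors. This map is an open immersion into $\gamma_0L_i\times U'$ followed by the projection. So it is good.

Finally, \eqref{rel} exhibits $X$ as the base change of $\nu_s$ to the irreducible variety of all the other matrices.
\end{proof}

\section{The reducible and resonant loci in $\cR$}\label{sec:res}

Let $X^\circ$ be the union of the connected components of $X$ that contain an irreducible representation. Put $\cR^\circ=(X^\circ\git H)\times_{\cP/W}\cP$. It is open and closed in $\cR$ and does not depend on $\beta$. Let $\cR^\circ(a)$ be its fibre over $a$.

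\begin{Theorem}\label{thm:res}
For every $a\in\cP$ the scheme $\cR^\circ(a)$ is normal, and $\pi$ induces a projective crepant resolution $\cR^\beta(a)\to\cR^\circ(a)$.
\end{Theorem}

\begin{proof}
\emph{The map $\pi$ is birational onto $\cR^\circ$.} Let $\cP_1\subset\cP$ be the dense open set where $\prod_{j\in J'}(-1)^{r_j-1}a_j\neq1$ for all $\varnothing\neq J'\subsetneq J$. Every representation over $\cP_1$ is irreducible, as one sees by taking determinants on a subrepresentation. Let $\cP_2\subset\cP_1$ be the dense open set where, in addition, the $a_j$ in each block are distinct. Over $\cP_2$ the flags are determined by $a$ and all points are stable. So $\pi$ is an isomorphism over $\cP_2$.

Since $Z^s\to\cP$ is smooth, every component of $Z^s$ has points over $\cP_2$. Hence $Z^s$ lies over $X^\circ$. Conversely, an irreducible representation with any invariant flags is stable. So every component of $X^\circ$ dominates $\cP/W$.

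The quotient $X^\circ\git H$ of a smooth affine variety is normal, and it is Cohen--Macaulay by \cite{HR}. The map $\cR^\circ\to X^\circ\git H$ is finite and flat. So $\cR^\circ$ is Cohen--Macaulay and each of its components dominates $\cP$. It follows that $\cR^\circ$ is reduced, of pure dimension $e+\dim\cP$, and that $\pi\colon\cR^\beta\to\cR^\circ$ is surjective and birational. In particular, the fibres of $\cR^\circ\to\cP$ have dimension $\leq e$.

\emph{The space $\cR^\circ$ is normal.} By Serre's criterion it suffices to show that the local ring $\mathcal O$ of each prime divisor $\Gamma\subset\cR^\circ$ is regular. The map $\cR^\circ\to X^\circ\git H$ is \'etale where the $a_j$ in each block are distinct. So we may assume that $s=a_i-a_j$ vanishes on $\Gamma$, for two indices $i,j$ of one block. By the bound on the fibres, $\Gamma$ dominates a component of the smooth hypersurface $s=0$ of $\cP$.

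The equation $s=0$ defines a smooth divisor in $\cR^\beta$. So $\pi$ is finite over the generic point of $\Gamma$. We claim that the fibre of $\pi$ over a general point $y\in\Gamma$ is connected. Granting this, $\mathcal O'=(\pi_*\mathcal O_{\cR^\beta})_\Gamma$ is a discrete valuation ring. It is finite over $\mathcal O$, has the same residue field, and has uniformizer $s\in\mathcal O$. Then $\mathcal O'=\mathcal O+s\mathcal O'$, and $\mathcal O'=\mathcal O$ by Nakayama's lemma.

We prove the claim. If $y$ is an irreducible representation, then $\pi^{-1}(y)$ is its variety of invariant flags with prescribed eigenvalues. This is a product of Springer fibres, hence connected.

This case covers $|J|\geq3$. Indeed, the hypersurface $s=0$ is then a coset of a connected subtorus. The exponent vector of a character that is constant on it has values $c+m$, $c-m$, $c$ at $i$, at $j$ and at the other indices. The indicator vector of a proper non-empty subset of $J$ is not of this form. So $y$ lies over $\cP_1$.

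There remains the case where $J$ is one block of size $2$ and $y$ is the class of a sum $\rho_1\oplus\rho_2$. A flag is now a line $\ell\subset V_I=\C^2$. It is stable if and only if no proper subrepresentation has $\ell$ as its subspace of $V_I$. At a stable point over $y$, the map $h_I$ thus has two eigenlines and a double eigenvalue. So it is a scalar.

The block triangular representations with subrepresentation $\rho_1$, quotient $\rho_2$ and scalar $h_I$ form a vector space $\mathcal E_{12}$, since \eqref{rel} is linear in the off-diagonal blocks. Define $\mathcal E_{21}$ likewise. Then $\pi^{-1}(y)$ is the union of the images of the stable parts of $\mathcal E_{12}\times\mathbb P^1$ and $\mathcal E_{21}\times\mathbb P^1$. Each image is irreducible or empty. If $\rho_1\cong\rho_2$, the images coincide. Otherwise both contain $\rho_1\oplus\rho_2$ with a general line. This proves the claim.

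\emph{Passage to the fibres.} By normality, $H^0(\cR^\beta,\mathcal O)=\mathcal O(\cR^\circ)$. The Grauert--Riemenschneider theorem \cite{GR} says that the higher direct images of the canonical bundle vanish under a resolution. With Proposition~\ref{prop:R}(4) it gives $H^i(\cR^\beta,\mathcal O)=0$ for $i>0$.

The point $a\in\cP$ is cut out by $\dim\cP$ global coordinate functions. They form a regular sequence on $\cR^\beta$. Cutting by them one at a time, the long exact sequences give
\[
H^0(\cR^\beta(a),\mathcal O)=\mathcal O(\cR^\circ(a)).
\]
As $\cR^\beta(a)$ is smooth, $\cR^\circ(a)$ is normal, and $\cR^\beta(a)\to\cR^\circ(a)$ is surjective with connected fibres. Every component of $\cR^\circ(a)$ has dimension $\geq e$ by Krull's theorem. So the map is birational. It is crepant because $\cR^\beta(a)$ has trivial canonical bundle.
\end{proof}

This proves Theorem~\ref{main}(3). If a stable module exists, then $X^\circ\neq\varnothing$. Under the slope condition, Proposition~\ref{prop:irr} then gives $X^\circ=X$. This proves Theorem~\ref{main}(4).

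\section{Families of connections}\label{sec:fam}

An \emph{admissible family} over $B$ consists of a smooth projective family of connected curves, disjoint sections $x$, relative local coordinates $z$ along them, and $\sigma$-stable sets $\Theta_x$ with multiplicities. The coefficients of the $q\in\Theta_x$ are regular functions on $B$, and the leading coefficient of each $q-q'$ with $q\neq q'$ vanishes nowhere. The parameters $\lambda$ and $\alpha$ are constant.

\subsection{Level structures}
We first express the formal conditions in terms of finitely many jets. Let $R$ be the coordinate ring of an affine scheme over $B$. Let $\sigma$ act on $V$ by the identity maps $V_q\to V_{\sigma q}$. Put $Q=\bigoplus q\cdot\mathrm{id}_{V_q}$ and
\[
E_0=(V\otimes R[\![w]\!])^\sigma\cong\bigoplus_IV_I\otimes R[\![w_I]\!],\qquad \fa=(\End V\otimes R[\![w]\!])^\sigma .
\]
Then $E_0$ is free of rank $n$ over $R[\![z]\!]$, and $\fa$ contains $z\End E_0$.

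For $P\in\fa$ write $P=P_{\rm d}+P_{\rm o}$, the block diagonal and off-diagonal parts for $V=\bigoplus V_q$. Put $P^0=P_{\rm d}(0)\in\bigoplus_I\End V_I\otimes R$. Define
\begin{align*}
\fk&=\{P\in\fa:\ [Q,P]\in\fa,\ P^0\text{ lower triangular}\},\\
\fk'&=\{P\in\fa:\ P_{\rm o}(0)=0,\ P^0\text{ lower triangular}\},\\
\fl&=\{P\in\fa:\ P^0\text{ strictly lower triangular}\}.
\end{align*}
Then $\fk\subset\fk'$ are algebras. By admissibility, $\fk$ is defined by constant orders of vanishing, and it contains $z^m\End E_0$ for some $m$. The lattice $\fk'$ is dual to $\fl$ for the pairing $\operatorname{Res}\operatorname{tr}(PP')\,dz/z$.

Let $\Delta$ be the diagonal matrix with entries $\lambda_j/r_j$. Consider the operators
\begin{equation}\label{op}
\zd+Q+\Phi,\qquad\Phi\in\Delta+\fl .
\end{equation}
This set is stable under conjugation by $G\in\fk^*$. Indeed, $G^{-1}QG=Q+G^{-1}[Q,G]$, and $G^{-1}[Q,G]$ lies in $\fl$ because $G(0)$ is block diagonal.

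A \emph{family of connections} over $R$ consists of the following:
\begin{enumerate}
\item[(i)] a vector bundle $E$ of rank $n$ on $C_R$;
\item[(ii)] for each $x$, a \emph{level structure}, i.e., a reduction to $\fk^*$ of the torsor of frames $E_0\xrightarrow{\sim}\widehat E_x$;
\item[(iii)] a relative connection with poles along $D$ only, for which $\delta$ has the form \eqref{op} in these frames.
\end{enumerate}

\begin{Lemma}\label{lem:split}\quad
\begin{enumerate}
\item Every operator \eqref{op} is conjugate under $\fk^*$ to one with $\Phi$ block diagonal.
\item For $R=\C$, these objects are the same as the parabolic modules of type $\Theta$ with exponents $\lambda$. A morphism of modules is parabolic if and only if it lies in $\fk$ at each $x$, and if and only if it lies in $\fk'$ at each $x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $P$ be off-diagonal. The matrix $1+P$ transforms $\Phi$ into a block diagonal $\Phi_1$ if and only if $\Phi_1=(\Phi+\Phi P)_{\rm d}$ and
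\[
[Q,P]=P(\Phi+\Phi P)_{\rm d}-(\Phi+\Phi P)_{\rm o}-\zd P .
\]
On off-diagonal matrices, $[Q,\cdot\,]$ has an inverse that raises the order in $w$. So this equation has a unique solution $P\in\fa$, by $w$-adic contraction. One has $P\in\fk$ and $\Phi_1^0=\Phi^0$.

(2) A block diagonal form gives the decomposition $\bigoplus M_I$. The standard flags give the lattice chains. Conversely, bases adapted to the chains give a frame in which $\delta$ has such a form.

Let $P$ intertwine two block diagonal forms $\Phi_1$ and $\Phi_2$. Then $[Q,P_{\rm o}]=P_{\rm o}\Phi_1-\Phi_2P_{\rm o}-\zd P_{\rm o}$. Comparing orders in $w$ gives $P_{\rm o}=0$. For a block diagonal $P$, the three conditions in (2) coincide. In particular, the level structure does not depend on the adapted bases.
\end{proof}

\subsection{Transport of the analytic data}
Singular directions may split when $b\in B$ moves. We therefore use a second description of $X$.

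Call a direction \emph{oscillating} for $q\neq q'$ if the leading term of $\varphi_q-\varphi_{q'}$ is purely imaginary along it. For a direction $\tau$ that is oscillating for no pair, let $\Dec_\tau=1+\bigoplus\Hom(V_{q'},V_q)$. The sum is over the pairs for which $e^{\varphi_q-\varphi_{q'}}$ decreases along $\tau$. Cut the circle at $x$ by such directions $\tau_i$ into short arcs, each with at most one oscillating direction for each pair.

Asymptotic lifts of the formal solutions on these arcs give a cochain $(u_i)\in\prod\Dec_{\tau_i}$ of transition matrices. The lifts can be changed by the group $\mathcal G=\prod(\Dec_{\tau_i}\cap\Dec_{\tau_{i+1}})$, with a twist by $\gamma(h)$ on the arc through $0$. Stokes matrices also give a cochain, by placing $S_d$ at a nearest $\tau_i$.

The theorems of Malgrange--Sibuya and Loday-Richaud \cite{LR,BV} state that \emph{$\mathcal G$ acts freely on the cochains, and each orbit comes from exactly one system of Stokes matrices, namely that of the module.} So the morphism
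\[
H_x\times\mathcal G\times\prod_d\Sto_d\longrightarrow H_x\times\prod_i\Dec_{\tau_i}
\]
is bijective. By Zariski's main theorem it is an isomorphism. Hence $X$ is the quotient, by the groups $\mathcal G$, of the variety defined by \eqref{rel} with cochains in place of Stokes matrices. The quotient map is a morphism with a section.

The same $\tau_i$ can be used for all $b$ near a given $b_0$, and the groups $\Dec_{\tau_i}$ do not change. The loops and paths on the curve can be transported continuously. We obtain $H$-equivariant isomorphisms $X_b\cong X_{b_0}$ that preserve the $h_I$. They are unchanged under refinement of the arcs. So the $X_b$ form a local system of varieties over $B$; compare \cite{Bo3}. The same follows for $Z$, $\cR(a)$ and $\cR^\beta(a)$. Over $\widetilde B$ we identify each of them with its fibre at the base point.

\begin{Lemma}\label{lem:hol}
Consider a family of connections over a smooth variety $T\to B$. Locally on $T$, in the classical topology, the analytic data with the flags of Lemma~\ref{lem:flag} are given by a holomorphic map to $Z$.
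\end{Lemma}

\begin{proof}
After an \'etale localization, $T=\operatorname{Spec}R$ and the level structures have frames. By Lemma~\ref{lem:split} we may assume that $\delta_I=w_I\frac{d}{dw_I}+\Psi$ on a basis $v_k$. The matrix $\Psi$ has entries in $R[\![w_I]\!]$, and $\Psi(0)$ is lower triangular with diagonal $\lambda$.

Give the monomial $w_I^mE_{kl}$ the weight $m+\alpha_k-\alpha_l$, where $E_{kl}$ sends $v_l$ to $v_k$. All terms of $\Psi-\operatorname{diag}(\lambda)$ have positive weight. Conjugate by $1+f\,w_I^mE_{kl}$, with $f\in R$ and a monomial of positive weight. This adds $(m+\lambda_k-\lambda_l)f$ to the coefficient of that monomial, and otherwise changes only terms of higher weight. So we can successively remove all terms with $m+\lambda_k-\lambda_l\neq0$. A remaining term has $m=\lambda_l-\lambda_k$, and its weight is $\beta_k-\beta_l>0$.

Write $\lambda_k=c_k+m_k$ with $m_k\in\Z$ and $0\leq\operatorname{Re}c_k<1$. On the basis $w_I^{-m_k}v_k$, the operator $\delta_I$ has a matrix $K_I$ with entries in $R$. Its diagonal is $(c_k)$, and its other entries vanish unless $c_k=c_l$ and $\beta_k>\beta_l$. Thus $h_I=\exp(-2\pi iK_I)$ is holomorphic on $T$. The flag of Lemma~\ref{lem:flag} is the constant flag given by this basis in order of decreasing $\beta_k$.

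We now have a formal transformation, with coefficients holomorphic on $T$, to a form $\zd+Q+K$ with $K$ block diagonal and independent of $w$. We apply Sibuya's theorem with parameters \cite{Si1,Si2}; see also \cite{BV}. \emph{If the non-zero differences $q-q'$ have nowhere vanishing leading coefficients, then such a transformation lifts, near any direction and any point of $T$, to a transformation holomorphic in $(w,t)$ on a sector, with the formal one as uniform asymptotic expansion.}

Finitely many such sectors cover the circle. The resulting cochains, links and matrices $A_i,A_i'$ are holomorphic in $t$. Their image in $X$ is therefore holomorphic too.
\end{proof}

\section{Construction of $\cM$ and the Riemann--Hilbert morphism}\label{sec:M}

Fix one block. In a family, $\Lambda_0/\Lambda_1$ for this block is a line bundle on the base, associated with a character of $\fk^*$. The \emph{moduli functor} assigns to a $B$-scheme the isomorphism classes of families of connections with stable fibres, together with a generator of this line bundle. This is the same as taking families up to twist by a line bundle from the base.

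\begin{Proposition}\label{prop:M}
The moduli functor is represented by a separated algebraic space $\cM$ of finite type over $B$. The map $\cM\to B$ is smooth, of pure relative dimension. The closed points of its fibre over $b$ form the set $\mathbf S(\Theta_b,\lambda,\alpha)$.
\end{Proposition}

\begin{proof}
\emph{The stack of all families.} Vector bundles on the curves form an algebraic stack, locally of finite type over $B$. A level structure is a point of a bundle with fibre $\GL(E_0/z^mE_0)$ modulo the image of $\fk^*$. A connection is a solution of affine linear conditions, and the generator is a point of a $\C^*$-torsor. So all families with generator form an algebraic stack $\mathcal N$, locally of finite type over $B$.

It is in fact of finite type. The poles of $\nabla$ on $E$ are bounded by a fixed divisor $D'$. Consider a step of the Harder--Narasimhan filtration of $E$ at which the slope drops by more than $\deg\Omega(D')$. This step is $\nabla$-invariant. By \eqref{fuchs}, its degree lies in a fixed finite set, and $\deg E$ is fixed. So only finitely many Harder--Narasimhan polygons occur, and the bundles form a bounded family.

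\emph{Stability is open.} By \eqref{fuchs}, the invariant subbundles in a family of finite type are parametrized by a scheme of finite type, locally closed in a union of Quot schemes. The level structure defines a quotient $\bigoplus_IV_I$ of the fibre $E_x$, with its flags. The set $J(F)$ is read off from the image of $E\cap F$ in this quotient. So $J(F)$ is a constructible function, and the stable locus is constructible by Chevalley's theorem.

Its inverse image on any smooth curve is open in the classical topology, by Lemma~\ref{lem:hol} and Proposition~\ref{prop:R}(1). Hence the stable locus $\cM\subset\mathcal N$ is Zariski open. Its points have no automorphisms, by Proposition~\ref{prop:R}(2) and the choice of a generator. So $\cM$ is an algebraic space. Its closed points are as stated, by Lemma~\ref{lem:split}.

\emph{Separatedness.} Take two stable families over the local ring of a point on a smooth curve, and an isomorphism $f$ between their generic fibres. The homomorphisms that lie in $\fk$ at each $x$ form a vector bundle. So the product of $f$ with a suitable power of the uniformizer extends, with non-zero reduction. This reduction is a parabolic morphism, hence an isomorphism by Proposition~\ref{prop:R}(2). Since $f$ preserves the generators, the power has exponent $0$. So $f$ extends to an isomorphism, which verifies the valuative criterion.

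\emph{Smoothness.} Fix a stable connection. Let $\mathcal K$ and $\mathcal L$ be the vector bundles equal to $\End E$ and $\End E\otimes\Omega$ outside $D$, with lattices $\fk$ and $\fl\,dz/z$ at $x\in D$. The connection gives a complex $\mathcal K\to\mathcal L$.

Along a small extension of Artin rings over $B$, frames and connection matrices lift locally on the curve. The obstruction to gluing lies in $\mathbb H^2(\mathcal K\to\mathcal L)$, and the relative tangent space is $\mathbb H^1(\mathcal K\to\mathcal L)$. By Serre duality, $\mathbb H^2$ is dual to the space of horizontal endomorphisms that lie in $\fk'$ at each $x$. By Lemma~\ref{lem:split}(2) and Proposition~\ref{prop:R}(2), these are the scalars. So the trace induces an isomorphism
\[
\mathbb H^2(\mathcal K\to\mathcal L)\longrightarrow\mathbb H^2(\mathcal O\to\Omega)=H^1(\Omega)=\C .
\]

It sends our obstruction to the obstruction to lifting $(\det E,\operatorname{tr}\nabla)$ with the prescribed polar parts. A line bundle on a curve always lifts. It has a connection with given polar parts exactly when the sum of the residues is minus its degree. The residues are constant, so this holds by \eqref{fuchs}. Hence the obstruction vanishes and $\cM\to B$ is smooth.

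The relative dimension is $2-\chi(\mathcal K)+\chi(\mathcal L)$. It is constant, since $\mathcal K$ and $\mathcal L$ differ from $\End E$ and $\End E\otimes\Omega$ by fixed lattices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (1) is Proposition~\ref{prop:M}, and parts (3) and (4) were proved in Section~\ref{sec:res}. Both sides of $\RH^+$ are second countable complex manifolds of pure dimension, by Propositions~\ref{prop:R} and~\ref{prop:M}. The map is holomorphic by Lemma~\ref{lem:hol}, applied to \'etale charts of $\cM$. It is bijective by \eqref{bij}, applied in each fibre. Injectivity and surjectivity force the two dimensions to be equal. A bijective holomorphic map between manifolds of equal dimension is an isomorphism.
\end{proof}

An \emph{isomonodromic family} is a local holomorphic section of $\cM\to B$ along which the analytic data, with their flags, are constant under transport.

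\begin{Corollary}[Geometric Painlev\'e property]\label{cor:GP}
Exactly one isomonodromic family passes through each point of $\cM\times_B\widetilde B$, and it extends holomorphically to all of $\widetilde B$. A rational function on $\cM$ that is defined at some point of such a family restricts to a meromorphic function on $\widetilde B$. The map $\cM\times_B\widetilde B\to\cR(a)\times\widetilde B$ is proper.
\end{Corollary}

\begin{proof}
Under $\RH^+$ these families become the constant sections, and the last map becomes $\pi\times\mathrm{id}$.
\end{proof}

\section{The fifth Painlev\'e equation and the Lax pairs of Noumi--Yamada}\label{sec:P5}

We use the notation of \cite{PT}. Thus $z$ is now the global coordinate on $\mathbb P^1$, $D=\{0,1,\infty\}$, $n=2$ and $\theta=\theta_\infty+1$. The base is $B=\C^*$ with coordinate $t$, and $\widetilde B=\C$. The points $0$ and $1$ are regular singular, with exponents $\pm\theta_0/2$ and $\pm\theta_1/2$. At $\infty$ the generalized eigenvalues are $\mp tz/2$, with exponents $(1\mp\theta)/2$. By \eqref{fuchs}, $\deg E=-1$.

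\emph{The space of connections.} Choose positive generic weights with $\sum\alpha_j<1/2$. Then stability means that no line subbundle of degree $\geq0$ is invariant. Write $E=\mathcal O(k)\oplus\mathcal O(-1-k)$ with $k\geq0$. The bundle $\Omega([0]+[1]+2[\infty])$ has degree $2$, so $\mathcal O(k)$ is invariant if $k\geq1$. Hence $k=0$, and stability says that $\mathcal O\subset E$ is not invariant. So $\cM$ consists of the operators
\[
\frac{d}{dz}+\frac1{z(z-1)}\begin{pmatrix}a_0+a_1z+a_2z^2&c_0+c_1z+c_2z^2+c_3z^3\\ b_0+b_1z&-a_0-a_1z-a_2z^2\end{pmatrix},\qquad (b_0,b_1)\neq(0,0),
\]
with the prescribed local data and with eigenlines of the residues at $0$ and $1$, modulo $\operatorname{Aut}E$. This is the space of \cite[Sections~4 and~6]{PT}, before the deletions made in \cite[Section~5.1]{PT}. We write $\cM(\theta_0,\theta_1,\theta_\infty)$ for its pullback to $\widetilde B=\C$.

\emph{The monodromy surface.} Put $s_1=2\cos\pi\theta_0$, $s_2=2\cos\pi\theta_1$ and $s_3=e^{\pi i\theta_\infty}$. After elimination of the links and the Stokes matrices, a representation is a pair of matrices in $\mathrm{SL}_2$. Their traces are $s_1$ and $s_2$, and their product has upper left entry $s_3$. The pair is taken modulo diagonal conjugation.

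The invariants are generated by the two upper left entries $x_1,x_2$ and by $y$, the product of the lower left entry of the first matrix and the upper right entry of the second. So $\cR(a)$ is the surface
\begin{equation}\label{surf}
y\,(s_3-x_1x_2)=(x_1^2-s_1x_1+1)(x_2^2-s_2x_2+1).
\end{equation}
The substitution $x_3=y+(s_1-x_1)(s_2-x_2)$ turns it into a cubic surface, the one of \cite[Section~3.2]{PS}.

\begin{Corollary}\label{cor:P5}
Let $(\theta_0,\theta_1,\theta_\infty)\in\C^3$ be arbitrary, and let $\widetilde\cR$ be the minimal resolution of \eqref{surf}. Then
\[
\RH^+\colon\ \cM(\theta_0,\theta_1,\theta_\infty)\longrightarrow\widetilde\cR\times\C
\]
is an analytic isomorphism. The same holds for every other choice of generic weights.
\end{Corollary}

\begin{proof}
The variety $X$ is irreducible by Proposition~\ref{prop:irr}. It has points over all of $\cP$, by \eqref{surf}, and so contains irreducible representations. Hence $\cR^\circ(a)=\cR(a)$. A crepant resolution of a normal surface is minimal. Now apply Theorem~\ref{main}.
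\end{proof}

For parameters that satisfy ``restr'' and are not exceptional, $\widetilde\cR$ is the space $\cR^{\rm geom}$ of \cite{PT}, by \cite[Remark~3.3]{PT}. For the remaining parameters the corollary goes beyond \cite{PT}. For example, $\theta_0=1$, $\theta_1=\theta=0$ is exceptional. The surface \eqref{surf} then has an $A_3$-singularity at $(x_1,x_2,y)=(-1,1,0)$. For each $t$, the connections over this point form a chain of three projective lines.

\begin{Remark}
The families proposed in \cite[Section~8]{PT} for the Lax pairs of Noumi--Yamada are also covered. They have rank $n\geq3$, a regular singularity at $0$, and the conjugates of $z^{2/n}+tz^{1/n}$ as generalized eigenvalues at $\infty$. This is an admissible family over $t\in\C^*$. Proposition~\ref{prop:R} gives $e=n-1$ for odd $n$ and $e=n-2$ for even $n$. Proposition~\ref{prop:irr} applies at $0$. So all of Theorem~\ref{main} and Corollary~\ref{cor:GP} hold for every $n$ and all exponents.
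\end{Remark}

\end{document}
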